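\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Local volume monotonicity]{Local volume monotonicity for the marked periods of a contact Anosov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Contact Anosov flow, marked length spectrum, Finsler metric, volume, Lipschitz subaction, positive Liv\v{s}ic theorem}

\begin{abstract}
A question of Croke and Dairbekov asks whether an inequality between two marked length spectra forces the same inequality between the volumes. On manifolds of dimension three and higher, the local form of this question was answered by Guillarmou and Lefeuvre for Riemannian metrics near an Anosov metric of nonpositive curvature. We prove the local form near every contact Anosov flow in every dimension, hence near every Anosov Riemannian or Finsler metric. Equality forces smooth conjugacy. The volume gap is bounded below by a power of the spread of the period ratios, with the optimal exponent. Our main tool is the Lipschitz subaction of Su and Thieullen, which we regularize and use as a contact Hamiltonian.
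\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A \emph{contact Anosov flow} is a triple $(M,\alpha,f)$, where $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $2d+1\geq3$, $\alpha$ is a $C^\infty$ contact form, and $f=(f^t)_{t\in\R}$ is the flow of the Reeb vector field $V$,
\[
\alpha(V)=1,\qquad \iota_Vd\alpha=0,
\]
this flow being assumed Anosov. It preserves the probability measure $\mu$ proportional to $\alpha\wedge d\alpha^d$. We write $Vu$ for the derivative of a function $u$ along the flow, and $\|\cdot\|_t$ for the $C^t$ norm, which is a H\"older norm when $t$ is not an integer.

\begin{definition}\label{Def:Periods}
Let $h\in C^\infty(M)$ and $\alpha_h:=e^h\alpha$. Assume $\|h\|_2\leq\epsilon_0$, where $\epsilon_0$ is the structural stability constant fixed in Appendix \ref{App}. Then the Reeb flow of $\alpha_h$ is Anosov, and every closed orbit $\gamma$ of $f$ is followed by a unique closed orbit $\gamma_h$ of that flow.
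\begin{enumerate}
\item The \emph{marked periods} of $\alpha_h$ are the numbers $\ell_h(\gamma):=\int_{\gamma_h}\alpha_h$.
\item The \emph{extremal period ratios} and their \emph{spread} are
\begin{gather*}
\lambda_-(h):=\inf_\gamma\log\frac{\ell_h(\gamma)}{\ell_0(\gamma)},\qquad
\lambda_+(h):=\sup_\gamma\log\frac{\ell_h(\gamma)}{\ell_0(\gamma)},\\
\Delta(h):=\lambda_+(h)-\lambda_-(h).
\end{gather*}
\item The \emph{volume ratio} is
\[
\nu(h):=\frac1{d+1}\log\frac{\int_M\alpha_h\wedge d\alpha_h^d}{\int_M\alpha\wedge d\alpha^d}
=\frac1{d+1}\log\int_Me^{(d+1)h}\,d\mu .
\]
\end{enumerate}
\end{definition}

Adding a constant to $h$ adds the same constant to $\lambda_-$, $\lambda_+$ and $\nu$. We prove that the volume ratio lies between the two extremal period ratios.

\begin{theorem}\label{Thm:Main}
Let $(M,\alpha,f)$ be a contact Anosov flow and let $s>2d+2$ be a noninteger. There exist $\epsilon,c,p>0$ such that, for every $h\in C^\infty(M)$ with $\|h\|_s\leq\epsilon$,
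\begin{enumerate}
\item \label{Main1} $\lambda_-(h)\leq\nu(h)\leq\lambda_+(h)$;
\item \label{Main2} if $\Delta:=\Delta(h)>0$, then
\[
\min\big(\nu(h)-\lambda_-(h),\ \lambda_+(h)-\nu(h)\big)\geq c\,\Delta^{1+2d/s}\,|\log\Delta|^{-p};
\]
\item \label{Main3} if one of the inequalities in item \ref{Main1} is an equality, there is a $C^\infty$ diffeomorphism $\Psi$, isotopic to the identity, such that $\Psi^*\alpha_h=e^{\nu(h)}\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
We combine the normal form of Theorem \ref{Thm:Normal} with the subactions of Lemma \ref{Lem:Subactions}. The details are at the end of section \ref{Sec:Normal}.
\end{proof}

In particular $\alpha$ has a $C^{2d+3}$ neighborhood in which longer marked periods imply a larger volume. The restriction to the forms $e^h\alpha$ is harmless, since by Gray's theorem every contact form close to $\alpha$ is diffeomorphic to one of them, at the cost of one derivative.

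The exponent $1+2d/s$ is optimal. Fix a closed orbit $\gamma$, a smooth bump function $\beta\geq0$ with $\beta(0)>0$ small, and let $h_r:=r^s\beta(d(\cdot,\gamma)^2/r^2)$. Then $\|h_r\|_s\leq\epsilon$ and $\nu(h_r)=O(r^{s+2d})$ as $r\to0$. By Lemma \ref{Lem:SecondOrder}, $\lambda_-(h_r)=O(r^{2s-2})$ and $\Delta(h_r)\asymp r^s$. Hence $\nu-\lambda_-=O(\Delta^{1+2d/s})$ along this family.

The next statement concerns geodesic flows. Finsler metrics are smooth and strongly convex, and need not be reversible. We write $F^*$ for the dual norm and $\Vol(F)$ for the Holmes--Thompson volume, which is the usual volume when $F$ is Riemannian.

\begin{corollary}\label{Cor:Finsler}
Let $F_0$ be a Finsler metric with Anosov geodesic flow on a closed connected manifold of dimension $k\geq2$. Let $F$ be a Finsler metric such that $F^*$ is sufficiently $C^{2k+1}$ close to $F_0^*$ on $\{F_0^*=1\}$. Assume that, for every closed geodesic $\gamma$ of $F_0$, every loop freely homotopic to $\gamma$ has $F$-length at least the $F_0$-length of $\gamma$. Then
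\[
\Vol(F)\geq\Vol(F_0),
\]
and in case of equality the two geodesic flows are $C^\infty$ conjugate.
\end{corollary}

For Riemannian metrics the hypothesis is the usual inequality between marked length spectra, because an Anosov metric has exactly one closed geodesic in each nontrivial free homotopy class \cite{Kli}.

The same method turns an inequality between periods into a pointwise inequality between forms, up to an error that is small compared with the spread. This part needs only a little more than two derivatives.

\begin{theorem}\label{Thm:Pointwise}
Let $s>2$ be a noninteger. There exist $\epsilon,C,p>0$ such that, if $h\in C^\infty(M)$, $\|h\|_s\leq\epsilon$ and $\Delta:=\Delta(h)>0$, then some $C^\infty$ diffeomorphism $\Psi$ isotopic to the identity satisfies
\[
\Psi^*\alpha_h=e^{g}\alpha,\qquad g\geq\lambda_-(h)-C\,\Delta^{2-2/s}\,|\log\Delta|^{p}.
\]
\end{theorem}

The paper has three further sections. In section \ref{Sec:Subactions} we convert an inequality between periods into a Lipschitz subaction for $h$, with a quadratic error. In section \ref{Sec:Regularized} we show that, when the spread is small, this subaction is close to a function as smooth as $h$. In section \ref{Sec:Normal} we use that function as a contact Hamiltonian and iterate. This produces a form diffeomorphic to $\alpha_h$ for which the quadratic error is negligible. Standard facts on Anosov flows are collected in Appendix \ref{App}.

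Croke and Dairbekov \cite{CD} answered their question for negatively curved surfaces, and for conformal metrics in any dimension. Cossarini and Sabourau \cite{CS} recently treated surfaces with Anosov geodesic flow, allowing Finsler metrics. In higher dimension the closest result is that of Guillarmou and Lefeuvre \cite{GL}. They prove the inequality among Riemannian metrics near an Anosov metric of nonpositive curvature, and in case of equality they obtain an isometry. Their proof needs the solenoidal injectivity of the X-ray transform on $2$-tensors, which to our knowledge is open for general Anosov metrics. It also needs an elliptic estimate that is specific to tensors. Corollary \ref{Cor:Finsler} has no curvature or injectivity hypothesis and is not restricted to Riemannian metrics. It is the analogue for closed manifolds of Ivanov's local monotonicity theorem for simple Finsler metrics on a disc \cite{Iv}.

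When one of the two Anosov splittings is $C^1$, Hamenst\"adt \cite{Ham} proved that equal marked length spectra give equal volumes in negative curvature, and Butt \cite{Butt} proved a H\"older estimate for the ratio of the volumes. Item \ref{Main1} of Theorem \ref{Thm:Main} gives the sharp bound locally, whatever the regularity of the splitting. The equality case is related to the smooth conjugacy theorems of Feldman and Ornstein \cite{FO} in dimension three, of Gogolev and Rodriguez Hertz \cite{GRH1,GRH2} under bunching or pinching, and of de la Llave, Marco and Moriy\'on \cite{LMM} for deformations. At the opposite end of Reeb dynamics, periods and volume are compared near Zoll forms in \cite{APB,AB}, also through normal forms.

The idea we start from is due to Su and Thieullen \cite{ST}. By penalizing the deviation of a path from the flow, they obtain a subaction $u$ from a Lax--Oleinik semigroup, and both $\Lip(u)$ and $\Lip(Vu)$ are bounded linearly by the Lipschitz constant of the observable. The earlier subactions of \cite{LT,PS} are only H\"older. The two Lipschitz bounds are exactly what is needed to use $u$ as a contact Hamiltonian with a quadratic error. They also give the optimal exponent, and a threshold $2d+2$ that does not depend on the flow. We borrow three other ideas. Pairing a subaction with the expansion of the volume comes from \cite{GL}. Lemma \ref{Lem:Journe} adapts the interpolation argument of Journ\'e \cite{Jou} and leads to a smooth version of the approximate Liv\v{s}ic theorem of Gou\"ezel and Lefeuvre \cite{GoL}. The iteration is of the type introduced by Moser \cite{Mos}.

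\begin{question}
\begin{enumerate}
\item Our results are local, and they leave open the global question of Croke and Dairbekov. Does item \ref{Main1} of Theorem \ref{Thm:Main} hold for any two contact forms joined by a path of forms with Anosov Reeb flows?
\item The normal form holds for $s>2$, while we need $s>2d+2$ for the volume. Does the volume inequality hold in a $C^2$ neighborhood?
\item Can the error term of Theorem \ref{Thm:Pointwise} be replaced by an arbitrarily small number?
\end{enumerate}
\end{question}

\section{Subactions and marked periods}\label{Sec:Subactions}

The letters $C,c$ denote positive constants that depend only on the flow and on the fixed exponents, such as $s$. A constant $C_t$ may also depend on $t$. We write $\langle\phi\rangle_\gamma$ for the average of $\phi$ along a closed orbit $\gamma$ of $f$, and $\|u\|_{\Lip}:=\|u\|_0+\Lip(u)$.

We use the theorem of Su and Thieullen in the case where the hyperbolic set is the whole manifold. Their ergodic minimizing value is then the infimum of the periodic averages.

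\begin{theorem}[{\cite[Theorem 1.3]{ST}}]\label{Thm:ST}
There is a constant $K$ with the following property. For every Lipschitz $\phi:M\to\R$ there is $u:M\to\R$, differentiable along the flow, such that
\[
\Lip(u)\leq K\Lip(\phi),\quad \Lip(Vu)\leq K\Lip(\phi),\quad \phi-Vu\geq\inf_\gamma\langle\phi\rangle_\gamma .
\]
\end{theorem}

To apply it we linearize the periods and the volume.

\begin{lemma}\label{Lem:SecondOrder}
There is a constant $C_0$ such that, if $\|h\|_2\leq\epsilon_0$, then for every closed orbit $\gamma$,
\[
\Big|\log\frac{\ell_h(\gamma)}{\ell_0(\gamma)}-\langle h\rangle_\gamma\Big|\leq C_0\|h\|_1^2,
\qquad
\Big|\nu(h)-\int h\,d\mu\Big|\leq C_0\|h\|_1^2 .
\]
\end{lemma}

\begin{proof}
The second estimate is Taylor's formula. For the first, let $L:=\|h\|_1$ and $\ell:=\ell_0(\gamma)$. By (A2) of Appendix \ref{App}, the orbit $\gamma_h$ has a parametrization $z(t)=\exp_{\gamma(t)}\xi(t)$, $t\in\R/\ell\mathbb{Z}$, with $|\xi|+|\nabla_t\xi|\leq CL$. Let $z_\theta(t):=\exp_{\gamma(t)}(\theta\xi(t))$ for $\theta\in[0,1]$. Then $|\partial_\theta z_\theta|\leq CL$ and $\partial_tz_\theta=V(z_\theta)+O(L)$. Since $\iota_Vd\alpha=0$, Stokes' formula gives
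\[
\int_z\alpha-\ell=\int_0^1\!\!\int_0^\ell d\alpha(\partial_\theta z_\theta,\partial_tz_\theta)\,dt\,d\theta=O(L^2\ell).
\]
Moreover $e^{h(z(t))}-1=h(\gamma(t))+O(L^2)$ and $\alpha(z'(t))=1+O(L)$. Hence
\[
\ell_h(\gamma)=\int_z\alpha+\int_z(e^h-1)\alpha=\ell\big(1+\langle h\rangle_\gamma+O(L^2)\big),
\]
and we take logarithms.
\end{proof}

The next lemma gives one subaction for each end of the range of period ratios.

\begin{lemma}\label{Lem:Subactions}
Assume $\|h\|_2\leq\epsilon_0$, $\lambda_-(h)=0$ and $\|h\|_1\leq L\leq1$. Let $\Delta:=\Delta(h)$. There exist $u_-,u_+$, differentiable along the flow, with $\|u_\pm\|_{\Lip}+\|Vu_\pm\|_{\Lip}\leq CL$, such that the functions
\[
\tau_-:=h-Vu_-+C_0L^2,\qquad \tau_+:=\Delta-h-Vu_++C_0L^2
\]
satisfy
\[
\tau_\pm\geq0,\qquad \Lip(\tau_\pm)\leq CL,\qquad \Delta\leq\sup_\gamma\langle\tau_\pm\rangle_\gamma\leq\Delta+2C_0L^2 .
\]
\end{lemma}

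\begin{proof}
By Lemma \ref{Lem:SecondOrder}, $\inf_\gamma\langle h\rangle_\gamma$ is within $C_0L^2$ of $0$, and $\sup_\gamma\langle h\rangle_\gamma$ is within $C_0L^2$ of $\Delta$. Apply Theorem \ref{Thm:ST} to $h$ and to $-h$, and normalize $u_\pm$ to have zero mean. The last assertion holds because $\langle Vu_\pm\rangle_\gamma=0$.
\end{proof}

The periodic averages of a nonnegative Lipschitz function bound its orbit integrals from above and its mean from below.

\begin{lemma}\label{Lem:Positive}
Let $\tau\geq0$ satisfy $\Lip(\tau)\leq L$, and let $\sigma:=\sup_\gamma\langle\tau\rangle_\gamma$.
\begin{enumerate}
\item \label{Pos1} For every $x\in M$ and $0<\delta\leq\frac12$,
\[
\int_0^1\tau(f^tx)\,dt\leq C\big(\sigma|\log\delta|+L\delta\big).
\]
\item \label{Pos2} If $0<\Delta\leq\min(\sigma,L)$, then $\int\tau\,d\mu\geq c\,\Delta\,(\Delta/L)^{2d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
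\emph{Item \ref{Pos1}.} By (A3), some $y$ with $d(x,y)\leq\delta$ lies on a closed orbit of period $\ell\leq C|\log\delta|$. As $\tau\geq0$, we have $\int_0^1\tau(f^ty)\,dt\leq(1+\ell)\sigma$. Replacing $y$ by $x$ changes this integral by at most $CL\delta$.

\emph{Item \ref{Pos2}.} Fix $t_0>0$ so small that, for every $x$, flowing a transverse disc $\Sigma_x$ of uniform size for time $t_0$ gives an embedded flow box of bounded distortion. Some closed orbit has average at least $\Delta/2$, so it contains a point $x$ with $\int_0^{t_0}\tau(f^tx)\,dt\geq t_0\Delta/2$. The same integral is at least $t_0\Delta/4$ at every $y\in\Sigma_x$ with $d(x,y)\leq c\Delta/L$. We integrate over this $2d$-dimensional disc, and use $\tau\geq0$ on the rest of $M$.
\end{proof}

Lemmas \ref{Lem:Subactions} and \ref{Lem:Positive} compare a gain $\Delta(\Delta/L)^{2d}$ with a loss $L^2$. This is not yet enough, because $L$ may be much larger than $\Delta$. For instance $\Delta=0$ whenever $\alpha_h$ is the pullback of $\alpha$ by a contact diffeomorphism close to the identity. The next two sections reduce $L$ by a change of coordinates.

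\section{The regularized subaction}\label{Sec:Regularized}

In this section $s>2$ is a noninteger and $m:=\lfloor s\rfloor$.

\begin{notation}\label{Not:Smoothing}
Cover $M$ by finitely many flow boxes, that is, charts in which $V$ is the first coordinate vector field. Let $(\chi_i)$ be a smooth partition of unity subordinate to them. Let $k\in C_c^\infty(\R^{2d+1})$ be supported in the unit ball, with integral $1$ and vanishing moments of orders $1,\dots,m$. Convolution with $k_\rho:=\rho^{-2d-1}k(\cdot/\rho)$ then fixes the polynomials of degree at most $m$. For small $\rho$, let $S^i_\rho$ be this convolution in the $i$th chart, defined near the support of $\chi_i$, and let $S_\rho:=\sum_i\chi_iS_\rho^i$. Each $S^i_\rho$ commutes with $V$. So if $w$ and $Vw$ are continuous,
\begin{equation}\label{Eq:Commute}
VS_\rho w=S_\rho Vw+\sum_i(V\chi_i)S^i_\rho w,\qquad\text{where}\quad\sum_iV\chi_i=0 .
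\end{equation}
\end{notation}

The aim of the section is the following estimate. Its important feature is that neither $v$ nor $Vv$ loses any derivative with respect to $h$.

\begin{proposition}\label{Prop:Linear}
There is $\rho_0>0$ with the following property. Assume $\|h\|_2\leq\epsilon_0$, $\lambda_-(h)=0$, $\|h\|_s\leq A$, and let $0<\rho\leq\rho_0$ satisfy
\begin{equation}\label{Eq:Scale}
\big(\Delta(h)+\|h\|_1^2\big)\log^2\rho\leq2A\rho^s .
\end{equation}
Then there exists $v\in C^\infty(M)$ such that
\begin{enumerate}
\item $\|v\|_1\leq C\|h\|_1$,
\item $\|h-Vv\|_0\leq CA\rho^s$,
\item $\|v\|_t+\|Vv\|_t\leq C_tA\rho^{s-t}$ for every $t\geq s$.
\end{enumerate}
\end{proposition}

The proof rests on a form of Journ\'e's lemma that tolerates a uniform error $b$. We say that a function on a local leaf is \emph{$A$-smooth} if its derivatives of orders $1,\dots,m$, and the $(s-m)$-H\"older constant of its $m$th derivative, are bounded by $A$.

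\begin{lemma}\label{Lem:Journe}
There is $r_1>0$ with the following property. Let $A,b>0$ and let $u:M\to\R$ satisfy $\Lip(u)\leq A$. Assume that, on every local unstable leaf and on every local weak stable leaf, $u$ is uniformly within $b$ of an $A$-smooth function. Then in each flow box, on every ball of radius $r\leq r_1$ centered near the support of $\chi_i$, the function $u$ is uniformly within $C(Ar^s+b)$ of a polynomial of degree at most $m$.
\end{lemma}

\begin{proof}
We make an affine change of coordinates, of uniformly bounded distortion, so that the center is $0$ and the tangent spaces at $0$ of the two foliations are the factors of $\R^{n_1}\times\R^{n_2}$. It suffices to treat the cubes $Q_r:=[-r,r]^{n_1+n_2}$. Let $p_r$ be a best uniform approximation of $u$ on $Q_r$ among polynomials of degree at most $m$, and put
\[
E(r):=\sup_{Q_r}|u-p_r|,\qquad\varphi(r):=Ar^s+b .
\]

\medskip
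\emph{Step 1. Plaques and grids.} Let $\eta>0$ be small. By (A1), if $r$ is small enough in terms of $\eta$, the leaf of the $i$th foliation through any point of $Q_{2r}$ contains the graph of an $\eta$-Lipschitz map over $[-3r,3r]^{n_i}$. The derivatives of that map up to order $m+1$ are bounded by $C$. We call such a graph an \emph{$i$-plaque}; it lies in $Q_{3r}$. By the contraction principle, the $1$-plaque through $(y_1,y_2)$ meets the $2$-plaque through $(y_1',y_2')$ at a single point, which is within $C\eta r$ of $(y_1',y_2)$.

Let $\mathcal T_i$ be the space of polynomials on $\R^{n_i}$ of degree at most $m$ in each variable, and let $\mathcal T:=\mathcal T_1\otimes\mathcal T_2$. Let $G_i\subset[-r,r]^{n_i}$ be the regular grid with $m+1$ points on each side. Interpolation by $\mathcal T_i$ on $G_i$, and by $\mathcal T$ on $G_1\times G_2$, has a unique solution. On the cube of radius $3r$ that solution is bounded by $C$ times the data. By scaling and continuity, this remains true when $\eta$ is small and the grid points are moved by $C\eta r$.

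\medskip
\emph{Step 2. Passing to a smaller scale.} Let $w:=u-p_{3r}$, and let $N$ be the largest modulus of a nonconstant coefficient of $p_{3r}$. By Taylor's formula, on any $i$-plaque, $w$ is within $C(\varphi(r)+Nr^{m+1})$ of an element of $\mathcal T_i$.

For $a_2\in G_2$ let $\Pi_1(a_2)$ be the $1$-plaque through $(0,a_2)$. For $a_1\in G_1$ let $\Pi_2(a_1)$ be the $2$-plaque through $(a_1,0)$. Their intersection points form a perturbation of $G_1\times G_2$. Let $P\in\mathcal T$ interpolate $w$ at these points, so that $|P|\leq CE(3r)$ on $Q_{3r}$. An $i$-plaque is within $C\eta r$ of a coordinate plane, so on it $P$ is within $C\eta E(3r)$ of an element of $\mathcal T_i$. Therefore, on any $i$-plaque, $w-P$ is within
\[
\Theta:=C\big(\varphi(r)+Nr^{m+1}+\eta E(3r)\big)
\]
of an element of $\mathcal T_i$.

On $\Pi_1(a_2)$ the function $w-P$ vanishes above a perturbation of $G_1$. Hence $|w-P|\leq C\Theta$ on every $\Pi_1(a_2)$. The $2$-plaque through an arbitrary point of $Q_r$ meets the plaques $\Pi_1(a_2)$ above a perturbation of $G_2$. Hence $|w-P|\leq C\Theta$ on $Q_r$.

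For $0<\theta<1$, the terms of $P$ of total degree greater than $m$ are bounded on $Q_{\theta r}$ by $C\theta^{m+1}E(3r)$. Discarding them, we obtain
\begin{equation}\label{Eq:Decay}
E(\theta r)\leq C\big(\varphi(r)+Nr^{m+1}\big)+C(\eta+\theta^{m+1})E(3r),
\end{equation}
where $C$ does not depend on $\theta$, $\eta$ or $r$.

\medskip
\emph{Step 3. Conclusion.} Let $r_1\leq1$ be small and let $R:=\sup_{r\leq r_1}E(r)/\varphi(r)$, which is finite because $b>0$. Let $1\leq j\leq m$. For $2r'\leq r_1$, the coefficients of degree $j$ of $p_{r'}-p_{2r'}$ are at most $CR\varphi(r')r'^{-j}$. For $r'\in[r_1/2,r_1]$, those of $p_{r'}$ are at most $CAr_1^{-m}$, because $\Lip(u)\leq A$. Summing over dyadic scales and using $j<s$, we find for $3r\leq r_1$
\[
N\leq CAr_1^{-m}+CR(A+br^{-m}),\qquad
Nr^{m+1}\leq C\big(r_1^{-m}+Rr_1^{m+1-s}\big)\varphi(r).
\]
We insert this in \eqref{Eq:Decay}, with $\eta:=\theta^{m+1}$, and use $\varphi(r)\leq\varphi(3r)\leq(3/\theta)^s\varphi(\theta r)$:
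\[
\frac{E(\theta r)}{\varphi(\theta r)}\leq C\theta^{-s}r_1^{-m}+C\big(\theta^{-s}r_1^{m+1-s}+\theta^{m+1-s}\big)R .
\]
Since $m+1>s$, we can fix $\theta$ and then $r_1$ so that the coefficient of $R$ is at most $\frac12$. At the remaining scales $\theta r_1/3\leq r\leq r_1$ we have $E(r)\leq CAr\leq C\varphi(r)$. Thus $R\leq C+R/2$, and $R\leq2C$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{Prop:Linear}]
Let $L:=\|h\|_1\leq CA$ and $\Delta:=\Delta(h)$.

\medskip
\emph{Step 1. A Lipschitz approximate coboundary.} Take $u_-$ and $\tau_-$ from Lemma \ref{Lem:Subactions}, and define
\[
u:=u_--\int_0^1(1-t)\,\tau_-\circ f^t\,dt .
\]
Then $\|u\|_{\Lip}\leq CL$. Differentiating along the flow, we get
\[
w:=h-Vu=\int_0^1\tau_-\circ f^t\,dt-C_0L^2 .
\]
Item \ref{Pos1} of Lemma \ref{Lem:Positive} with $\delta=\rho^{s+1}$, together with \eqref{Eq:Scale}, gives
\begin{equation}\label{Eq:Rest}
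\|w\|_0\leq C(\Delta+L^2)|\log\rho|+CL\rho^{s+1}\leq\frac{CA\rho^s}{|\log\rho|}.
\end{equation}

\medskip
\emph{Step 2. Regularity along the leaves.} Let $\vartheta$ be the contraction rate in (A1), and let $T:=(s/\vartheta)|\log\rho|$. The local weak stable leaf of $x$ is parametrized by $f^t(y)$, with $y\in W^s_{\rm loc}(x)$ and $t$ small. We have
\[
u(f^ty)=u(f^Ty)-\int_t^T(h-w)(f^{t'}y)\,dt' .
\]
By \eqref{Eq:Rest}, this differs from
\[
G(y,t):=u(f^Tx)-\int_t^Th(f^{t'}y)\,dt'
\]
by at most $CLe^{-\vartheta T}+(T+1)\|w\|_0\leq CA\rho^s$. By (A1) and the chain rule, $h\circ f^{t'}$ is $CAe^{-\vartheta t'}$-smooth on $W^s_{\rm loc}(x)$ for $t'\geq0$. Hence $G$ is $CA$-smooth, with $C$ independent of $T$. Reversing time gives the same conclusion on local unstable leaves.

Lemma \ref{Lem:Journe} therefore applies with $b=CA\rho^s$. On every ball of radius $r\in[\rho,r_1]$, the function $u$ is within $CAr^s$ of a polynomial of degree at most $m$.

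\medskip
\emph{Step 3. Convolution.} Let $\rho_0$ be small compared with $r_1$ and with the flow boxes. The operators $S^i_r$ fix the polynomials of Step 2. Hence, for $\rho\leq r\leq\rho_0$ and every integer $j\geq0$,
\[
\|S^i_\rho u-u\|_0\leq CA\rho^s,\qquad \|S^i_ru-S^i_{2r}u\|_j\leq C_jAr^{s-j}.
\]
We sum the second estimate over $r=\rho,2\rho,4\rho,\dots$ up to the scale $\rho_0$, where $\|S^i_ru\|_t\leq C_t\|u\|_0\leq C_tA$. We obtain
\[
\|S^i_\rho u\|_t\leq C_tA\rho^{s-t},\qquad t\geq s .
\]
For $t>s$ this is a geometric series. For $t=s$ it is the usual dyadic characterization of $C^s$, valid because $s$ is not an integer. We also have
\[
\|S^i_\rho h-h\|_0+\|S^i_\rho w\|_0\leq CA\rho^s,\qquad
\|S^i_\rho h\|_t+\|S^i_\rho w\|_t\leq C_tA\rho^{s-t}\quad(t\geq s).
\]

Let $v:=S_\rho u$. Item 1 follows from $\|u\|_{\Lip}\leq CL$. By \eqref{Eq:Commute},
\begin{gather*}
Vv=S_\rho h-S_\rho w+\sum_i(V\chi_i)S^i_\rho u,\\
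h-Vv=(h-S_\rho h)+S_\rho w-\sum_i(V\chi_i)(S^i_\rho u-u).
\end{gather*}
The first identity gives item 3 and the second gives item 2.
\end{proof}

\section{The normal form}\label{Sec:Normal}

We now show that, after a change of coordinates, $h$ is essentially no larger than its spread.

\begin{theorem}\label{Thm:Normal}
Let $s>2$ be a noninteger. There exist $\epsilon,C,p>0$ such that, for every $h\in C^\infty(M)$ with $\|h\|_s\leq\epsilon$, there are $g\in C^\infty(M)$ and a $C^\infty$ diffeomorphism $\Psi$, isotopic to the identity, satisfying
\begin{enumerate}
\item $\Psi^*\alpha_h=e^{\lambda_-(h)}\alpha_g$,
\item $\|g\|_2\leq\epsilon_0$, $\lambda_-(g)=0$ and $\Delta(g)=\Delta(h)=:\Delta$,
\item $\|g\|_t\leq C\Delta^{1-t/s}|\log\Delta|^p$ for $0\leq t\leq s$, if $\Delta>0$,
\item $g=0$, if $\Delta=0$.
\end{enumerate}
\end{theorem}

The proof uses two lemmas. The first describes the effect of a contact Hamiltonian. For $v\in C^\infty(M)$, let $Y_v$ be the vector field defined by
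\[
\alpha(Y_v)=-v,\qquad \iota_{Y_v}d\alpha=dv-(Vv)\alpha .
\]
It satisfies $\|Y_v\|_t\leq C_t\|v\|_{t+1}$. Let $(\psi^\theta)$ be its flow and let $\psi:=\psi^1$.

\begin{lemma}\label{Lem:Gauge}
For $h,v\in C^\infty(M)$ we have $\psi^*\alpha_h=\alpha_{h'}$, where
\begin{equation}\label{Eq:Gauge}
h'=h\circ\psi-\int_0^1(Vv)\circ\psi^\theta\,d\theta .
\end{equation}
Moreover
\begin{enumerate}
\item \label{Gauge1} $\|h'-(h-Vv)\|_0\leq C(\|h\|_1+\|Vv\|_1)\|v\|_1$;
\item \label{Gauge2} if $\|h\|_2,\|h'\|_2\leq\epsilon_0$ and $\|v\|_1\leq c$, then $\ell_{h'}(\gamma)=\ell_h(\gamma)$ for every $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Cartan's formula the Lie derivative of $\alpha$ along $Y_v$ is $-(Vv)\alpha$, which gives \eqref{Eq:Gauge}. Item \ref{Gauge1} follows because $\psi^\theta$ moves points by at most $C\|v\|_1$. For item \ref{Gauge2}, the curve $\psi^{-1}(\gamma_h)$ is a closed Reeb orbit of $\alpha_{h'}$ with period $\ell_h(\gamma)$. It stays within $\delta_0$ of $\gamma$, so it equals $\gamma_{h'}$ by the uniqueness in (A2).
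\end{proof}

The second lemma is the inductive step. We allow a large $C^s$ norm, because this is needed to prove that the limit is $C^\infty$.

\begin{definition}\label{Def:Controlled}
Fix a noninteger $s>2$ and $0<\omega<s-2$, and let $\kappa:=\omega/(2s)$. For $A\geq1$ and $r>0$ small, we say that $h\in C^\infty(M)$ is \emph{$(A,r)$-controlled} if
\[
\|h\|_0\leq Ar^s,\qquad\|h\|_s\leq A,\qquad Ar^{s-2}\leq r^\omega,\qquad\lambda_-(h)=0 .
\]
\end{definition}

By interpolation, the first two conditions give $\|h\|_t\leq CAr^{s-t}$ for $0\leq t\leq s$. In particular $\|h\|_2\leq Cr^\omega\leq\epsilon_0$ for small $r$, so that $\lambda_-(h)$ is defined.

\begin{lemma}\label{Lem:Step}
There exist $r_*>0$ and $C_*\geq2$, depending only on the flow, $s$ and $\omega$, with the following property. Let $h$ be $(A,r)$-controlled with $r\leq r_*$, and let $\rho\in[r^{1+\kappa},r]$ satisfy $\Delta(h)\log^2\rho\leq\rho^s$. Then there exists $v\in C^\infty(M)$ such that the function $h'$ of \eqref{Eq:Gauge} satisfies
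\begin{enumerate}
\item \label{Step1} $\|Y_v\|_t\leq CAr^{s-1-t}$ for $0\leq t\leq s-1$;
\item \label{Step2} $\|h'\|_0\leq C_*A\rho^s$ and $\|h'\|_s\leq C_*A$;
\item \label{Step3} $\|h'\|_t\leq C_t(\|h\|_t+A\rho^{s-t})$ for $t\geq s$;
\item \label{Step4} $\|h'\|_2\leq\epsilon_0$ and $\lambda_\pm(h')=\lambda_\pm(h)$;
\item \label{Step5} if $\rho=r^{1+\kappa}$, then $h'$ is $(C_*A,\rho)$-controlled.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L:=Ar^{s-1}$, so that $\|h\|_1\leq CL$. Definition \ref{Def:Controlled} gives
\begin{equation}\label{Eq:Small}
L\leq r^{1+\omega}\leq\rho,\qquad L^2\leq Ar^{s+\omega}\leq r^{\omega/2}A\rho^s .
\end{equation}
Thus \eqref{Eq:Scale} holds if $r_*$ is small. Let $v$ be given by Proposition \ref{Prop:Linear}.

Interpolating between $\|v\|_1\leq CL$ and $\|v\|_s\leq CA$ gives item \ref{Step1}. In particular $\|Y_v\|_1\leq Cr^\omega\leq1$. Interpolating between $\|h-Vv\|_0\leq CA\rho^s$ and $\|h-Vv\|_s\leq CA$ gives $\|h-Vv\|_1\leq CA\rho^{s-1}$, and so $\|Vv\|_1\leq CL$. By Lemma \ref{Lem:Gauge} and \eqref{Eq:Small},
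\[
\|h'\|_0\leq\|h-Vv\|_0+CL^2\leq CA\rho^s .
\]
For $t\geq s$ we have $\|Y_v\|_t\leq C_tA\rho^{s-t-1}$. We apply the composition estimate of (A5) to both terms of \eqref{Eq:Gauge}, and use $L\leq\rho$:
\[
\|h'\|_t\leq C_t\big(\|h\|_t+\|Vv\|_t+LA\rho^{s-t-1}\big)\leq C_t\big(\|h\|_t+A\rho^{s-t}\big).
\]
This proves items \ref{Step2} and \ref{Step3}.

Interpolation now gives $\|h'\|_2\leq CA\rho^{s-2}\leq Cr^\omega$, so item \ref{Step4} follows from Lemma \ref{Lem:Gauge}. Finally, if $\rho=r^{1+\kappa}$ and $r_*$ is small,
\[
C_*A\rho^{s-2}\leq C_*r^{\omega+\kappa(s-2)}=C_*r^{\kappa(s-2-\omega)}\rho^\omega\leq\rho^\omega .\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Thm:Normal}]
Take $\omega:=(s-2)/2$, fix $r_0\leq\min(r_*,e^{-1})$, and define
\[
r_{j+1}:=r_j^{1+\kappa},\qquad A_j:=C_*^j .
\]
Since $|\log r_j|\geq(1+\kappa)^j$, we have $A_j\leq|\log r_j|^{p_0}$ for some $p_0>0$. By Lemma \ref{Lem:SecondOrder}, $|\lambda_\pm(h)|\leq C\epsilon$. So, for small $\epsilon$, the function $h_0:=h-\lambda_-(h)$ is $(1,r_0)$-controlled.

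As long as $\Delta\log^2r_{j+1}\leq r_{j+1}^s$, Lemma \ref{Lem:Step} transforms an $(A_j,r_j)$-controlled function $h_j$ into an $(A_{j+1},r_{j+1})$-controlled function $h_{j+1}$ with the same spread. Let $\psi_j$ be the corresponding diffeomorphism and let $\Psi_j:=\psi_0\circ\dots\circ\psi_{j-1}$. Then $\Psi_j^*\alpha_{h_0}=\alpha_{h_j}$.

\medskip
\emph{Step 1. The case $\Delta>0$.} The function $\rho^s/\log^2\rho$ increases from $0$ to $+\infty$ on $(0,1)$. Let $\rho_\Delta$ be the point where it equals $\Delta$. If $\epsilon$ is small, then $\rho_\Delta<r_0$, and
\[
\Delta\leq\rho_\Delta^s\leq\Delta\log^2\Delta .
\]
Let $j$ be such that $r_{j+1}\leq\rho_\Delta<r_j$. The functions $h_0,\dots,h_j$ are defined. We apply Lemma \ref{Lem:Step} once more, to $h_j$, with $\rho=\rho_\Delta$. The resulting function $g$ satisfies items 1 and 2. By interpolation, $\|g\|_t\leq CA_j\rho_\Delta^{s-t}$ for $0\leq t\leq s$. Since $A_j\leq|\log\Delta|^{p_0}$, this is item 3.

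\medskip
\emph{Step 2. The case $\Delta=0$: convergence.} The iteration never stops, and $\|h_j\|_2\to0$. Embed $M$ in a Euclidean space. Item \ref{Step1} of Lemma \ref{Lem:Step} and (A5) give, for some constant $B$,
\[
\|\Psi_j\|_{s-1}\leq B^{j+1},\qquad\|\Psi_{j+1}-\Psi_j\|_0\leq B^{j+1}r_j^{s-1}.
\]
The sequence $r_j$ decays faster than any exponential. By interpolation, $\Psi_j$ converges in $C^t$ for every $t<s-1$, and in particular in $C^1$. The limit $\Psi$ satisfies
\[
\Psi^*\alpha_{h_0}=\alpha,\qquad\Psi^*(\alpha_{h_0}\wedge d\alpha_{h_0}^d)=\alpha\wedge d\alpha^d .
\]
It is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. Being a $C^1$ limit of the $\Psi_j$, it is isotopic to the identity and conjugates $f$ to the Reeb flow of $\alpha_{h_0}$.

\medskip
\emph{Step 3. The case $\Delta=0$: smoothness.} Fix a noninteger $S>s$. Item \ref{Step3} of Lemma \ref{Lem:Step} gives, by induction,
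\[
\|h_j\|_S\leq B_S^j\big(\|h_0\|_S+r_j^{s-S}\big)
\]
for some constant $B_S$. Let $A':=r_j^{s-S-\omega}$. For $j$ large enough,
\[
\|h_j\|_S\leq A',\qquad\|h_j\|_0\leq A_jr_j^s\leq A'r_j^S,\qquad A'r_j^{S-2}=r_j^{s-2-\omega}=r_j^\omega .
\]
So $h_j$ is $(A',r_j)$-controlled for the exponents $(S,\omega)$, and $r_j$ is smaller than the corresponding $r_*$.

We restart the iteration from $h_j$ with these exponents. As in Step 2, it converges to a diffeomorphism $\Phi$, of class $C^t$ for every $t<S-1$, that conjugates $f$ to the Reeb flow of $\alpha_{h_j}$. By item \ref{Step1} of Lemma \ref{Lem:Step}, $\Phi$ tends uniformly to the identity as $j\to\infty$. The homeomorphism $\Psi^{-1}\circ\Psi_j\circ\Phi$ commutes with $f$, and it is close to the identity when $j$ is large. By (A4) it equals $f^{t_0}$ for some $t_0$. Hence $\Psi=\Psi_j\circ\Phi\circ f^{-t_0}$ is of class $C^t$ for every $t<S-1$. As $S$ is arbitrary, $\Psi$ is $C^\infty$.
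\end{proof}

We can now prove the results of the introduction.

\begin{proof}[\bf Proof of Theorem \ref{Thm:Main}]
Let $g$ be given by Theorem \ref{Thm:Normal}. Volume is invariant under diffeomorphisms, so
\[
\nu(h)-\lambda_-(h)=\nu(g),\qquad\lambda_+(h)-\nu(h)=\Delta-\nu(g).
\]
If $\Delta=0$, then $g=0$. Both quantities vanish and $\Psi^*\alpha_h=e^{\nu(h)}\alpha$.

Assume $\Delta>0$, and let $L:=C\Delta^{1-1/s}|\log\Delta|^p$ be the bound on $\|g\|_1$ in Theorem \ref{Thm:Normal}. Since $\Delta\leq C\epsilon$, we may assume $\Delta\leq L\leq1$. Apply Lemma \ref{Lem:Subactions} to $g$. We have $\int Vu_\pm\,d\mu=0$, so Lemma \ref{Lem:SecondOrder} gives
\[
\nu(g)\geq\int\tau_-\,d\mu-2C_0L^2,\qquad\Delta-\nu(g)\geq\int\tau_+\,d\mu-2C_0L^2 .
\]
By item \ref{Pos2} of Lemma \ref{Lem:Positive},
\[
\int\tau_\pm\,d\mu\geq c\Delta(\Delta/L)^{2d}\geq c\,\Delta^{1+2d/s}|\log\Delta|^{-2dp}.
\]
On the other hand $L^2=C\Delta^{2-2/s}|\log\Delta|^{2p}$. The hypothesis $s>2d+2$ says exactly that $2-2/s>1+2d/s$. So for small $\epsilon$ the error $2C_0L^2$ is at most half of the lower bound. This proves item \ref{Main2}, after renaming $p$.

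In particular both inequalities of item \ref{Main1} hold, and are strict, when $\Delta>0$. Items \ref{Main1} and \ref{Main3} follow.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{Cor:Finsler}]
Let $M:=\{F_0^*=1\}$ and let $\alpha$ be the restriction of the Liouville form. Then $d=k-1$ and the Reeb flow is the geodesic flow of $F_0$. The radial map from $M$ to $\{F^*=1\}$ pulls the Liouville form back to $\alpha_h$, where $h:=-\log F^*|_M$. The Holmes--Thompson volume is a dimensional constant times the contact volume, so $\Vol(F)/\Vol(F_0)=e^{k\nu(h)}$.

The orbit $\gamma_h$ projects to a closed geodesic of $F$ of length $\ell_h(\gamma)$, freely homotopic to the projection of $\gamma$. The hypothesis therefore gives $\lambda_-(h)\geq0$. Theorem \ref{Thm:Main}, with $s=2k+\frac12$, gives $\nu(h)\geq0$. If $\nu(h)=0$, then $\nu(h)=\lambda_-(h)$, and item \ref{Main3} provides the conjugacy.
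\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Thm:Pointwise}]
Let $g_0$ be the function given by Theorem \ref{Thm:Normal}, and let $L:=C\Delta^{1-1/s}|\log\Delta|^p\leq1$ be the bound on $\|g_0\|_1$. Let $u_-$ be the subaction of Lemma \ref{Lem:Subactions} for $g_0$, and let $v:=S_\rho u_-$. Both $u_-$ and $Vu_-$ have Lipschitz norm at most $CL$. By \eqref{Eq:Commute},
\[
\|v\|_1+\|Vv\|_1\leq CL
\]
uniformly in $\rho$, and $Vv\to Vu_-$ uniformly as $\rho\to0$. We choose $\rho$ so that $\|Vv-Vu_-\|_0\leq L^2$. By item \ref{Gauge1} of Lemma \ref{Lem:Gauge}, the time one map of $Y_v$ pulls $\alpha_{g_0}$ back to $\alpha_{g'}$, where
\[
g'\geq g_0-Vu_--CL^2\geq-CL^2 .
\]
We compose this map with the diffeomorphism of Theorem \ref{Thm:Normal}, and take $g:=\lambda_-(h)+g'$.
\end{proof}

\appendix
\section{Anosov flows and H\"older norms}\label{App}

We state here the standard facts used above. A general reference is \cite{FH}. A contact Anosov flow on a closed connected manifold is topologically mixing.

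\medskip
\noindent\textbf{(A1) Invariant foliations.} The unstable and weak stable foliations are transverse, of complementary dimensions, with continuous tangent distributions. Their local leaves, and the local stable leaves, are $C^\infty$ with bounds of every order that do not depend on the leaf. There is $\vartheta>0$ such that, for $j\geq1$ and $t\geq0$,
\[
\big\|D^j\big(f^t|_{W^s_{\rm loc}(x)}\big)\big\|+\big\|D^j\big(f^{-t}|_{W^u_{\rm loc}(x)}\big)\big\|\leq C_je^{-\vartheta t}.
\]
See \cite{LMM}.

\medskip
\noindent\textbf{(A2) Continuation of closed orbits.} There is $\delta_0>0$ such that every vector field $Z$ sufficiently $C^1$ close to $V$ is Anosov and has the following property. For every closed orbit $\gamma:\R/\ell\mathbb{Z}\to M$ of $V$, exactly one closed orbit of $Z$ admits an orientation preserving parametrization $z:\R/\ell\mathbb{Z}\to M$ with $d(z(t),\gamma(t))\leq\delta_0$ for all $t$. This is structural stability together with expansivity.

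The Lipschitz shadowing lemma \cite{FH,Pil} improves $\delta_0$ to $C\|Z-V\|_0$. Choose the parametrization $z(t)=\exp_{\gamma(t)}\xi(t)$ with $\xi\perp V$. Differentiating this orthogonality relation, and using that $z'$ is parallel to $Z$, we obtain
\[
|\xi|+|\nabla_t\xi|\leq C\|Z-V\|_0 .
\]
The Reeb field of $\alpha_h$ is $V_h=e^{-h}(V+\zeta)$, where $\zeta\in\ker\alpha$ depends linearly on $dh$. Hence $\|V_h-V\|_j\leq C\|h\|_{j+1}$ for $j=0,1$ and $\|h\|_2\leq1$. We fix $\epsilon_0\leq1$ so small that, whenever $\|h\|_2\leq\epsilon_0$, the above applies to $Z=V_h$ and gives $|\xi|\leq\delta_0/2$.

\medskip
\noindent\textbf{(A3) Density of closed orbits.} For every $x\in M$ and $0<\delta\leq\frac12$, a closed orbit of period at most $C|\log\delta|$ passes within $\delta$ of $x$. Indeed, by specification \cite{Bow}, the segment $f^{[-T,T]}(x)$ is followed at a fixed small distance by a closed orbit of period at most $2T+C$. By hyperbolicity that orbit passes within $Ce^{-\vartheta T}$ of $x$.

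\medskip
\noindent\textbf{(A4) Small symmetries.} A homeomorphism that commutes with $f$ and is sufficiently close to the identity equals $f^{t_0}$ for some $t_0$. Indeed, by expansivity it has the form $x\mapsto f^{t(x)}(x)$ with $t(x)$ small. The function $t(x)$ is continuous and invariant, hence constant by transitivity.

\medskip
\noindent\textbf{(A5) H\"older norms.} For $0\leq a<b$ and $0\leq\theta\leq1$,
\[
\|u\|_{(1-\theta)a+\theta b}\leq C\|u\|_a^{1-\theta}\|u\|_b^\theta .
\]
If $(\psi^\theta)$ is the flow of a smooth vector field $Y$ with $\|Y\|_1\leq1$, then for $t\geq1$ and $|\theta|\leq1$,
\[
\|u\circ\psi^\theta\|_t\leq C_t\big(\|u\|_t+\|u\|_1\|Y\|_t\big).
\]
The first estimate is in \cite[Appendix A]{Hor}. The second follows from the composition estimate proved there and Gr\"onwall's lemma.

\end{document}
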